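\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Ainf}{A_{\mathrm{inf}}}
\newcommand{\perf}{\mathrm{perf}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Frac}{Frac}

\theoremstyle{plain}
\newtheorem{claim}{Claim}[subsection]
\newtheorem{lemma}[claim]{Lemma}
\newtheorem*{theorem}{Theorem}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
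\newtheorem*{note}{Note}
\newtheorem{example}[claim]{Example}
\newtheorem*{remark}{Remark}

\begin{document}

\title{Semi-stable Models of Shimura Varieties of Level $\Gamma(p)$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that Shimura varieties of abelian type with full level $p$ structure have potentially semi-stable reduction at every odd prime $p$ where the group is unramified.
For the moduli space of principally polarized abelian varieties of any dimension we also include $p=2$ and the cusps.
Before any ramified base change we obtain a regular, log smooth model.
The proof constructs a smooth compactification of the Lang map of an arbitrary adjoint group, and then carries its local rings from characteristic $p$ to mixed characteristic.
\end{abstract}

\section{Introduction}

McMurdy \cite{M} computed the stable model of $X_0(125)$ at $5$, and conjectured a description of the stable model of $X_0(p^3)$ in which every component has a moduli-theoretic meaning.
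For curves this subject is now well developed.
Coleman and McMurdy \cite{CM} treated $X_0(p^3)$, and Weinstein \cite{W} found semi-stable models of modular curves of every level at odd primes.
For Shimura varieties of higher dimension, most work concerns parahoric level or level $\Gamma_1(p)$; see \cite{YZZ} and \cite{PR} for recent results.

The next case is the principal level $\Gamma(p)$, where the supercuspidal representations of depth zero appear.
For curves it is due to Edixhoven \cite{E}, Bouw--Wewers \cite{BW} and Edixhoven--Parent \cite{EP}.
Yoshida \cite{Y} treated Lubin--Tate spaces and Harris--Taylor varieties using Drinfeld bases, which require a one-dimensional formal group.
For general groups the closest work is that of Takaya \cite{T}.
He regards a level structure as a point of an equivariant compactification of the group, an idea which we also use.
He obtains proper models, finds affinoids which reduce to Deligne--Lusztig varieties, and recovers Yoshida's model in the Lubin--Tate case.
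This leaves the singularities undetermined in general.
To our knowledge, neither a regular nor a semi-stable model was known for Siegel varieties of level $\Gamma(p)$ and genus $g\geq 2$.

Let $k=\bar{\F}_p$ and $W=W(k)$.
Call a flat $W$-scheme of finite type a \emph{good model} if it is regular and log smooth over $W$, with special fiber supported on a strict normal crossings divisor.
For a regular scheme with such a special fiber, log smoothness means that the complete local rings at $k$-points have the form $W[[z_0,\dots,z_d]]/(w-p)$, where
\begin{equation}\label{Eq:w}
w=z_0^{a_0}\cdots z_l^{a_l}\ \text{ with some $a_i$ prime to $p$,}\quad\text{or}\quad
w=(1+z_d)z_0^{a_0}\cdots z_l^{a_l}\ \text{ with $l<d$.}
\end{equation}

\begin{theorem}
(1) Let $p$ be odd, and take a Shimura datum of abelian type whose group has a reductive model $\cG$ over $\Z_p$.
Let $K^p$ be neat, let $K(p)$ be the kernel of $\cG(\Z_p)\to\cG(\F_p)$, and let $\cS/W$ be the integral canonical model of level $\cG(\Z_p)K^p$.
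The Shimura variety of level $K(p)K^p$ has a $\cG(\F_p)$-equivariant good model which is projective over $\cS$.

(2) Let $p$ be any prime, $g\geq1$, and $N\geq3$ prime to $p$.
The Siegel variety $\mathcal{A}_{g,Np}$ over $W[1/p]$ has a smooth compactification with a good model which is projective over $W$.

(3) After a finite extension of $W$, these models become strictly semi-stable by a projective modification which leaves the Shimura variety unchanged.
\end{theorem}

The proof has two halves.
In Section \ref{Sec:Lang} we compactify the Lang map of any adjoint group, in any characteristic, by a smooth variety with normal crossings boundary.
Lafforgue \cite{L} constructed a toroidal compactification for $\mathrm{PGL}_n$ by a different method.
In Section \ref{Sec:Model} we show that this compactification governs the level $p$ cover in mixed characteristic.
Tilting gives such a comparison up to purely inseparable maps, which can change singularities.
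We remove that ambiguity by lifting each complete local ring and counting degrees.
Section \ref{Sec:Shimura} deduces the Theorem and relates the construction to the too-supersingular disk of \cite{M}.

We will often use \emph{toroidal resolution}: a log regular scheme is resolved by log blow-ups, functorially for smooth strict morphisms \cite[VIII, \S3]{IT}.
This preserves log smoothness and group actions.
We always end with a barycentric subdivision, so that the boundary is an ordered union of regular invariant divisors with strict normal crossings.

\section{Compactification of the Lang Map}\label{Sec:Lang}

Let $G$ be an adjoint reductive group over $\Z_p$ and put $\Gamma=G(\F_p)$.
Choose a Borel pair over $\Z_p$ with torus $T$ and opposite unipotent groups $U^\pm$.
Over $W$, let $\alpha_1,\dots,\alpha_r$ be the simple roots and $\omega_1,\dots,\omega_r$ the fundamental coweights.
The coordinates $\tau_i=\alpha_i(\tau)$ embed $T$ in $\A^r$.

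Let $Z$ be the wonderful compactification of $G_W$, with its action of $H=G\times G$ (see \cite{DS}).
It is smooth and projective, and it contains the open cell $U^+\times\A^r\times U^-$, on which the boundary divisors $Z_1,\dots,Z_r$ are given by $\tau_i=0$.
The translates of this cell under the Weyl group of $H$ cover $Z$, and we call them \emph{charts}.
Each chart is a linear representation of $T\times T$.
The map
$$\pi:G\times\A^r\times G\to Z,\qquad (g_1,\tau,g_2)\mapsto g_1\tau g_2$$
is smooth and surjective.
Let $\widehat Z\to Z$ be the $\Gm^r$-torsor of trivializations of the $\cO(Z_i)$.
The canonical sections give a smooth $H$-invariant map $e:\widehat Z\to\A^r$.
On each fiber of $e$, the group $H$ acts transitively with smooth orbit maps.

We now work over $k$.
Let $F$ be the Frobenius of $G$, and let $G$ act on $Z$ by $g*z=gzF(g)^{-1}$.
The Lang map $\cL(x)=x*1$ makes $G$ a $\Gamma$-torsor over itself.
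Since $\cL(g_1\tau g_2)=g_1*\tau*\cL(g_2)$, extending $\cL$ comes down to extending $(\tau,z)\mapsto\tau*z$.
As $\tau$ degenerates, the path from $z$ to $\tau*z$ breaks into a chain of orbits.
We first measure the pieces of this chain, and then show that the chains form a toroidal variety.

\subsection{Lengths of a Broken Orbit}

Let $K$ range over algebraically closed extensions of $k$ with a real valuation $v$, and let $\cO$ be the valuation ring.
Embed $Z$ equivariantly in $\mathbb{P}(V)$ for a representation $V$ of $H$, on which $G$ acts through $*$.
The lattice $V\otimes\cO$ defines a valuation on $V\otimes K$.

Let $\tau\in T(K)\cap\A^r(\cO)$ and $z\in G(\cO)$.
Represent $z$ by a vector $\hat z$ of valuation zero, with $T$-weight components $\hat z_\chi$.
We travel from $1$ to $\tau$ through the points
\begin{equation}\label{Eq:Path}
\omega_1(\tau_1)\cdots\omega_{i-1}(\tau_{i-1})\,\omega_i(a),\qquad 0\leq v(a)\leq v(\tau_i),\quad i=1,\dots,r.
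\end{equation}
At $s=v(a)$, the translate of $\hat z$ by this point has valuation
$$\psi_i(s)=\min_\chi\Big(v(\hat z_\chi)+\sum_{i'<i}\langle\chi,\omega_{i'}\rangle v(\tau_{i'})+\langle\chi,\omega_i\rangle s\Big).$$
This is a concave function on $[0,v(\tau_i)]$ whose slopes are integers in a fixed interval $[-m_0,m_0]$.
For $j=(i,m)$ with $|m|\leq m_0$, let $\ell_j(\tau,z)$ be the length of the interval on which $\psi_i$ has slope $m$.
Number these pairs $j=1,\dots,\nu$, by increasing $i$ and then by decreasing $m$.

\begin{claim}\label{Claim:Ideals}
There are finitely many fractional ideals on $\A^r\times G$, trivial on $T\times G$, whose valuations span the same $\Q$-vector space of functions of $(\tau,z)$ as the $\ell_j$.
\end{claim}
\begin{proof}
Put $\Phi_{i,m}=\max_s(\psi_i(s)-ms)$ for $|m|\leq m_0+1$.
Since $\psi_1(0)=0$ and $\psi_{i+1}(0)=\psi_i(v(\tau_i))$, each $\Phi_{i,m}$ is a linear combination of the $\ell_j$.
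Conversely $\Phi_{i,m-1}-\Phi_{i,m}=\sum_{m'\geq m}\ell_{i,m'}$.

Write $\psi_i(s)-ms=\min_\chi(b_\chi+m_\chi s)$.
By the minimax theorem,
$$\Phi_{i,m}=\min_\theta\Big(\sum\theta_\chi b_\chi+v(\tau_i)\max\big(0,\sum\theta_\chi m_\chi\big)\Big),$$
where $\theta$ runs over the standard simplex.
The minimum occurs at a vertex of one of the two rational polytopes into which $\sum\theta_\chi m_\chi=0$ cuts the simplex.
So a fixed multiple of $\Phi_{i,m}$ is the valuation of an ideal generated by finitely many monomials in the $\tau_{i'}^{\pm1}$ and the coordinates of $\hat z$.
\end{proof}

\begin{claim}\label{Claim:Invariance}
For $g_1,g_2\in G(\cO)$, the numbers $\ell_j(\tau,\cL(g_2))$ depend only on $x=g_1\tau g_2$.
They are unchanged by left multiplication by $G(\cO)$ and right multiplication by $\Gamma$.
\end{claim}
\begin{proof}
The point $x$ determines the $v(\tau_i)$, so we may take the same $\tau$ in two decompositions $g_1\tau g_2=g_1'\tau g_2'$.
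Then $h=g_2'g_2^{-1}$ and $\tau h\tau^{-1}$ are both integral, and $\cL(g_2')=h*\cL(g_2)$.
It suffices to show that $\tau'h\tau'^{-1}$ is integral for each $\tau'$ in \eqref{Eq:Path}.

The reduction of $h$ lies in the parabolic whose roots satisfy $v(\alpha(\tau))\geq0$.
Hence $h=h_-h_+$, with $h_+$ an integral point of that parabolic and $h_-$ an integral point of the opposite unipotent radical.
The conjugates of $h_+$ along \eqref{Eq:Path} are integral.
Therefore those of $h_-$ are integral at both ends of the path.
They are integral throughout, because the valuation of each root coordinate is monotone.
The last assertion follows from $\cL(g_2\gamma)=\cL(g_2)$.
\end{proof}

\subsection{Gluing Broken Orbits}

Let $M$ be the normalized blow-up of $\A^r\times G$ in the product of the ideals of Claim \ref{Claim:Ideals}.
On $M$, each $\ell_j$ is the valuation of an effective $\Q$-Cartier divisor $D_j$.
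Define the normal variety
$$\widehat M=\Spec_M\bigoplus_{a\in\Z^\nu}\cO_M\Big(\Big\lfloor\sum a_jD_j\Big\rfloor\Big)\,q^a.$$
The torus $\Gm^\nu$ acts on $\widehat M$ with geometric quotient $M$.
Locally on $M$, the quotient stack is the quotient of a finite $M$-scheme by a finite diagonalizable group.
A $K$-point $(\tau,z,q)$ of the open set $M^\circ=T\times G\times\Gm^\nu$ extends to an $\cO$-point of $\widehat M$ exactly when
\begin{equation}\label{Eq:Integral}
\tau\in\A^r(\cO),\qquad z\in G(\cO),\qquad v(q_j)=\ell_j(\tau,z)\ \text{ for all }j.
\end{equation}

On $M^\circ$ put $z_0=z$, put $z_j=\omega_i(q_j)*z_{j-1}$ for $j=(i,m)$, and put $\epsilon_i=\tau_i/\prod_m q_{i,m}$.
The functions $(\epsilon,q,z_0,\dots,z_\nu)$ embed $M^\circ$ in $\Gm^r\times\A^\nu\times G\times Z^\nu$.
Let $Q$ be the open part of the closure defined by the following condition: whenever $q_j=0$ with $j=(i,m)$, both $z_{j-1}$ and $z_j$ have a nonzero component of $\omega_i$-weight $m$.

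\begin{claim}\label{Claim:Chains}
$\widehat M$ is the normalization of $Q$.
\end{claim}
\begin{proof}
The condition defining $Q$ says that $\psi_i$ has slope $m$ along the whole $j$-th step of the path.
So a $K$-point of $M^\circ$ extends to $Q$ exactly when \eqref{Eq:Integral} holds.
On a normal variety, regularity and nonvanishing of functions can be tested on such points.

On $\widehat M$, then, the $\epsilon_i$ are units and the $q_j$ are regular.
The vectors $\hat z_j=q_j^{-m}\,\omega_i(q_j)*\hat z_{j-1}$ are regular and nowhere zero.
This gives a morphism $\widehat M\to Q$.
On the normalization of $Q$, suitable powers of the ideals of Claim \ref{Claim:Ideals} are generated by monomials in $q$, and the functions defining $\widehat M$ are regular.
This gives the inverse.
\end{proof}

The next argument is an algebraic form of the gluing of gradient lines in Morse theory.
The spaces $S_j$ in it are pieces of the interpolation space of Drinfeld and Gaitsgory \cite{DG}.
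Chains of one-parameter subgroups were used to compactify $G$ itself by Martens and Thaddeus \cite{MT}.

\begin{claim}\label{Claim:Toroidal}
$\widehat M$, with boundary $\widehat M\setminus M^\circ$, is log smooth over $k$.
\end{claim}
\begin{proof}
Fix a $k$-point of $Q$.
For each $j=(i,m)$, some chart $\Omega_j$ contains both $z_{j-1}$ and $z_j$.
This is clear if $q_j\neq0$.
If $q_j=0$, their weight $m$ components define one point of $Z$ lying in the closure of both $\omega_i$-orbits, and any chart containing that point will do.

Over $\Omega_j$, trivialize $\widehat Z$ as $\widehat\Omega_j=\Omega_j\times\Gm^r$ using the boundary coordinates.
Let $\Gm$ act through $\omega_i$ on $\Omega_j$ and trivially on the second factor.
This differs from its action through $H$ by a cocharacter of $\Gm^r$, which commutes with $H$.
The map $e$ is equivariant for a diagonal action on $\A^r$.
Let
$$S_j\subset\widehat\Omega_j\times\A^1\times\widehat\Omega_j,\qquad \Delta_j\subset\A^r\times\A^1\times\A^r$$
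be the closures of the graphs of these actions.
A coordinate $y$ of weight $a$ contributes the equation $y'=q^ay$ if $a\geq0$, and $y=q^{-a}y'$ if $a<0$.
From these equations we see that $S_j\to\Delta_j$ is smooth.
We claim that
\begin{equation}\label{Eq:Gluing}
S_1\times_{\widehat Z}\cdots\times_{\widehat Z}S_\nu\longrightarrow \Delta_1\times_{\A^r}\cdots\times_{\A^r}\Delta_\nu
\end{equation}
is also smooth.
By the Jacobian criterion, it is enough that the map
$$\bigoplus_{j=1}^{\nu}T_{S_j/\Delta_j}\longrightarrow\bigoplus_{j=1}^{\nu-1}T_{\widehat Z/\A^r,\,z_j}$$
recording the mismatch at each junction be onto.

Each summand on the right is spanned by the values $\eta(z_j)$ of weight vectors $\eta\in\mathrm{Lie}(H)$.
Let $a_j$ be the weight of $\eta$ under the cocharacter $(\omega_i,F\omega_i)$ of the $j$-th step.
These cocharacters are all dominant, so the $a_j$ are all nonnegative or all nonpositive.
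In the first case the vector field $(\eta,0,q_j^{a_j}\eta)$ is tangent to the graph, and hence to $S_j$ over $\Delta_j$.
We may therefore start with $\eta(z_j)$ and propagate it forward through $S_{j+1},\dots,S_\nu$, taking the zero vector on the earlier factors.
In the second case we use $(q_j^{-a_j}\eta,0,\eta)$ to propagate backward.
Either way the mismatch is $\pm\eta(z_j)$ at the $j$-th junction and zero elsewhere.
So \eqref{Eq:Gluing} is smooth.

In the target of \eqref{Eq:Gluing}, the locus where all coordinates are invertible is a torus embedded by characters.
The normalization of its closure is a toric variety.
Closure and normalization commute with smooth base change.
By Claim \ref{Claim:Chains}, a $\Gm^r$-torsor over $\widehat M$ is thus locally smooth over a toric variety, with $M^\circ$ corresponding to the torus.
\end{proof}

\begin{claim}\label{Claim:Lang}
There is a smooth projective $G\times\Gamma$-equivariant compactification $\widetilde G$ of $G_k$, with strict normal crossings boundary, such that both the identity and $\cL$ extend to morphisms $\widetilde G\to Z$.
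\end{claim}
\begin{proof}
Pull the ideals of Claim \ref{Claim:Ideals} back along the smooth map $(g_1,\tau,g_2)\mapsto(\tau,\cL(g_2))$.
Integrally closed ideals are determined by their valuations, so by Claim \ref{Claim:Invariance} the integral closures descend along $\pi$.
Hence the pullbacks of $M$, the $D_j$ and $\widehat M$ descend as well.
We obtain a projective modification $Z'\to Z$, trivial over $G$, and a log smooth variety $\widehat M'$ with $\widehat M'/\Gm^\nu=Z'$.
Both are $G\times\Gamma$-equivariant.
On the pullback of $\widehat M$ the Lang map is $g_1*\epsilon*z_\nu$, which is regular and $\Gm^\nu$-invariant.
So it extends to $Z'$.

Apply toroidal resolution to $\widehat M'$ and take the stack quotient by $\Gm^\nu$.
We get a smooth stack with finite diagonalizable inertia, in which $G$ is the complement of an ordered strict normal crossings divisor.
By Bergh's theorem \cite[Theorem 1.2]{Be}, blow-ups and root constructions turn such a stack into one whose coarse space is smooth with strict normal crossings boundary.
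The process is functorial for smooth stabilizer-preserving morphisms.
It is therefore equivariant, and trivial over $G$.
The resulting coarse space is projective over $Z'$, and we take it for $\widetilde G$.
\end{proof}

\subsection{The Model in Characteristic $p$}\label{Sec:CharP}

Fix a dominant minuscule cocharacter $\mu$.
Let $U_\mu$ be the commutative unipotent group whose roots satisfy $\langle\alpha,\mu\rangle=-1$.
We write its points as $n(t)$, in root coordinates $t=(t_1,\dots,t_d)$.
Over $W$ define
$$\bB=\widehat Z\times_{\A^r}\A^1,\qquad\text{where}\quad u\mapsto\big(u^{\langle\alpha_i,\mu\rangle}\big)_i.$$
This is smooth over $\A^1$ and equals $G\times\Gm$ where $u\neq0$.
It carries an action of $H\times\Gm$, with $\Gm$ scaling $u$.
The section $\mu(u)$ extends over $u=0$, and its orbit map $H\times\A^1\to\bB$ is smooth and surjective.
So if $A$ is strictly henselian and $E\in A$ is not a zero divisor, the points of $\bB(A)$ over $u=E$ form the double coset $G(A)\mu(E)G(A)$.

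The map $\widetilde G\times_{\cL,Z}\widehat Z\to\A^r$ is log smooth, since the forms $d\log e_i$ are independent along the fibers of the torsor.
Take its saturated base change to $\A^1$ and apply toroidal resolution.
The result is a smooth $k$-variety $\bY$, log smooth over $\A^1$, with a projective $G\times\Gm\times\Gamma$-equivariant map to $\bB_k$.
Where $u\neq0$ this map is $(x,u)\mapsto(\cL(x),u)$.

The quotient $\bY/\Gamma$ is a projective modification of the smooth variety $\bB_k$.
It therefore has a relatively ample divisor supported on $u=0$, and the connected group $G\times\Gm$ preserves that divisor.
Hence $\bY/\Gamma$ is the blow-up of a $G\times\Gm$-invariant ideal $I$ which contains a power of $u$.

For $b\in G(k)$, set
$$R^\flat=k[[u,t]],\qquad B^\flat=b\,\mu(u)\,n(t)\in\bB(R^\flat),\qquad Y^\flat=\bY\times_{\bB}\Spec R^\flat.$$
The map $(g,t,u)\mapsto g*(b\mu(u)n(t))$ to $\bB_k$ is smooth.
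Indeed $dF=0$, so $G$ acts infinitesimally by left translation, and $U_\mu$ is transverse to the left $G$-orbits over $u=0$.
It follows that $Y^\flat$ is regular, and that the reduced locus $Y_0^\flat$ where $u=0$ has strict normal crossings.
By log smoothness, the complete local ring at a closed point is
$$\Lambda^\flat=k[[z_0,\dots,z_d]],\qquad\text{with $u=w$ as in \eqref{Eq:w}.}$$
Put $J=(z_0\cdots z_l)$ and $\bar\Lambda=\Lambda^\flat/J$.
Let $x\in G(\Lambda^\flat[1/u])$ be the tautological solution of $\cL(x)=B^\flat$.

\begin{claim}\label{Claim:Insep}
(1) We have $x=g_1\tau g_2$, with $g_1,g_2\in G(\Lambda^\flat)$ and each $\tau_i$ a unit times a monomial.
For every root $\alpha$ and every valuation $v\geq0$ on $\Lambda^\flat$ with $v(u)<\infty$, we have $|v(\alpha(\tau))|\leq v(u)/(p-1)$.

(2) Each $t_a$ is a $p$-th power in $\bar\Lambda$.
\end{claim}
\begin{proof}
Since $x$ extends to a point of $Z(\Lambda^\flat)$, it lifts along $\pi$.
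The $\tau_i$ are invertible away from $u=0$, so they have the stated form.
Now $F(x)=(B^\flat)^{-1}x$, and $u\Ad(B^\flat)^{-1}$ is integral because $\mu$ is minuscule.
In an $\F_p$-basis of $\mathfrak g=\mathrm{Lie}(G)$ this gives $p\,v(\Ad x)\geq v(\Ad x)-v(u)$.
So $v(\Ad x)\geq-v(u)/(p-1)$, which proves (1).

For (2), fix $i\leq l$, localize at $(z_i)$, and let $\partial=\partial/\partial z_j$ with $j\neq i$.
Let $\eta\in\mathrm{Lie}(U_\mu)$ have coordinates $\partial t_a$.
As $\partial$ kills $F(x)$, we have $\partial B^\flat\,(B^\flat)^{-1}=\partial x\,x^{-1}$.
The left side lies in $u^{-1}\Ad(b)\eta+\mathfrak g$, and by (1) the right side lies in $\mathfrak g+\Ad(x)\mathfrak g$.
So modulo $z_i$, the vector $\Ad(b)\eta$ is in the image of the integral matrix $P=u\Ad(x)$.

If $p>2$ then $P\equiv0$.
If $p=2$, the entrywise square of $P$ is $u\Ad(B^\flat)^{-1}P$.
Modulo $z_i$ it has the same rank as $P$, so $u\Ad(B^\flat)^{-1}$ is injective on the image of $P$.
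But it sends $\Ad(b)\eta$ to $u^2\eta\equiv0$.
In both cases $\eta\equiv0$ modulo $z_i$.
Hence every monomial of $t_a$ which is not in $J$ has all its exponents divisible by $p$.
\end{proof}

\section{Regular Model at Level $\Gamma(p)$}\label{Sec:Model}

In this section we move the ideal $I$ to mixed characteristic and use it to define a model.
We then lift each ring $\Lambda^\flat$ to a regular ring $\Lambda$, map $\Spec\Lambda$ to the model, and show that the map identifies $\Lambda$ with a complete local ring.
Throughout, $C$ denotes a complete algebraically closed extension of $W[1/p]$ with $v(p)=1$.
Its residue field is $k_C$, the maximal ideal of $\cO_{C^\flat}$ is $\fm$, and $\Ainf=W(\cO_{C^\flat})$.

\subsection{Definition of the Model}

A \emph{display} $\cP$ will mean a prismatic $G$-$\mu$-display in the sense of Ito \cite{I}.
It assigns to each bounded prism $(A,(E))$ over the base, compatibly with maps of prisms, a $G$-torsor $\cP(A)$ with a Frobenius of type $\mu$.
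In a trivialization the Frobenius is a point $B\in\bB(A)$ over $u=E$.
A change of trivialization replaces $B$ by $gB\varphi(g)^{-1}$.
We use two results from \cite[\S1.1]{I}, valid for all reductive groups and all $p$.
\begin{itemize}
\item[(I1)] Let $A$ be a power series ring over $W$, with $\varphi$ raising the variables to the $p$-th power, and let $E$ have constant term $\pm p$.
Then displays over the ring $A/E$ are equivalent, by evaluation, to displays over the prism $(A,(E))$.
\item[(I2)] A display over $k$ has a deformation over $W[[t_1,\dots,t_d]]$ which is universal for complete regular local $W$-algebras with residue field $k$.
A deformation over this ring is universal if every deformation over the prism $(W[y]/y^2,(p))$ comes from it.
\end{itemize}

\begin{lemma}\label{Lemma:Normal}
Let $\fS=W[[u,t]]$ and $E=u-p$.
The universal deformations are exactly those isomorphic to one with matrix $b\,\mu(E)\,n(t)$ over $\fS$, for some $b\in G(W)$.
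This holds for any reductive group, so universality is preserved on passing to the adjoint group.
\end{lemma}
\begin{proof}
Since $\varphi$ is bijective on $W$, a display over $k$ has a matrix $b\mu(-p)$.
A deformation over $W[y]/y^2$ has matrix $g_1b\mu(-p)g_2$ with $g_1\equiv g_2\equiv1$ modulo $y$.
Write $g_2=g_3\,n([\eta]y)$ with $\eta\in k^d$ and $\mu(p)g_3\mu(p)^{-1}$ integral, and move $g_3$ to the left.
As $\varphi(y)=0$, a change of trivialization removes the left factor.
What remains is obtained from $b\mu(E)n(t)$ by the map of prisms $u\mapsto0$, $t\mapsto[\eta]y$.
Now apply (I1) and (I2).
\end{proof}

\begin{definition}
Let $\cS$ be a smooth quasi-projective $W$-scheme.
A $\Gamma$-torsor $X\to\cS[1/p]$ is \emph{versal} if there is a display $\cP$ on the $p$-adic completion of $\cS$ with the following properties.\\
\indent(a) On the complete local ring at each $k$-point, $\cP$ is a universal deformation.\\
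\indent(b) Functorially in perfectoid rings over $\cS$, the tilt of the pullback of $X$ is the torsor of Frobenius-fixed points of $\cP$ modulo $p$, that is, of solutions of $\cL(x)=B$.
\end{definition}

Fix a versal torsor.
For $s\in\cS(\cO_C)$, the reduction of $\cP(\Ainf)$ modulo $p$ gives a point of $\bB(\cO_{C^\flat})$.
Let $h(s)$ be the valuation of $I$ at this point.
It is independent of all choices because $I$ is $G\times\Gm$-invariant.

\begin{claim}\label{Claim:Ideal}
For every sufficiently divisible $\kappa\geq1$ there is a unique integrally closed ideal $\cI$ on $\cS$, containing a power of $p$, with $v(\cI(s))=\kappa h(s)$ for all $s$.
\end{claim}
\begin{proof}
Uniqueness holds by the valuative criterion for integral closure, so the question is local.
Let $R$ be the $p$-adic completion of an affine open with \'etale coordinates $t$.
Evaluate $\cP$ on the prism $(R[[u]],(u-p))$, and let $f_1,\dots,f_a$ generate the pullback of $I$ to $(R/p)[[u]]$.
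This ideal contains a power of $u$, so $h<p^m$ for large $m$.

The ring $R_m=R[p^{1/p^m},t^{1/p^m}]$ is free of rank $p^{m(d+1)}$ over $R$, and $R_m/p=(R/p)[[u]]^{1/p^m}/u$.
Lift $f_i^{1/p^m}$ to $f_i'\in R_m$.
At every point above $s$ we have $\min_i v(f_i')=h(s)/p^m$.
By Gauss's lemma, the coefficients of the norm of $\sum f_i'T_i$ generate an ideal of $R$ with valuation $p^{md}h(s)$.
Take the integral closure of a power of this ideal.
\end{proof}

We define $\cY$ to be the normalization in $X$ of the blow-up of $\cS$ along $\cI$.
It is $\Gamma$-equivariant and projective over $\cS$, with generic fiber $X$.

\subsection{Specialization}

Fix $s\in\cS(k)$.
By Lemma \ref{Lemma:Normal} we may write $R=\widehat\cO_{\cS,s}=\fS/E$, in such a way that $\cP(\fS)$ modulo $p$ has the matrix $B^\flat$ of Section \ref{Sec:CharP}.
Let $Y=\cY\times_\cS\Spec R$, with reduced special fiber $Y_0$.
Let $R_\infty$ be the $p$-adic completion of the union of the rings $R_m=R[p^{1/p^m},t^{1/p^m}]$.
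It is perfectoid, and its tilt is the $u$-adically completed perfection of $R^\flat$.
By (b), the pullback $X_\infty$ of $X$ to $R_\infty[1/p]$ is an affinoid perfectoid space whose tilt is the completed perfection of $Y^\flat[1/u]$.
So a $C$-point of $X_\infty$ gives points of both $Y(\cO_C)$ and $Y^\flat(\cO_{C^\flat})$.

\begin{claim}\label{Claim:c}
There is a $\Gamma$-equivariant morphism $c:(Y_0^\flat)^\perf\to Y_0$ over $k[[t]]$ which, for every $C$-point of $X_\infty$, sends its reduction in $Y_0^\flat(k_C)$ to its reduction in $Y_0(k_C)$.
The fibers of $c$ over closed points are finite and nonempty.
\end{claim}
\begin{proof}
For $f\in IR^\flat$, let $Y_f^\flat$ be the affine open on which $f$ generates $I$.
Let $V_f\subset X_\infty$ be the untilt of the rational subset $|I|\leq|f|$.
The scheme $Y_f^\flat$ is normal and finite over $R^\flat[I/f]$, so the power-bounded functions on $V_f^\flat$ form the completed perfection of $\cO(Y^\flat_f)$.
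By \cite[Theorem 6.3]{Sc}, the quotient of $\cO^\circ(V_f)$ by its topologically nilpotent elements is therefore $\cO(Y_f^\flat\cap Y_0^\flat)^\perf$.

At every $C$-point of $V_f$ we have $v(\cI)=\kappa v(f^\sharp)$, and every point of $Y_f^\flat\cap Y_0^\flat$ is the reduction of such a point.
So $(f^\sharp)^\kappa$ generates $\cI\cO^\circ(V_f)$.
Since $\cO^\circ(V_f)$ is integrally closed in $\cO(V_f)$, we obtain a map $\Spec\cO^\circ(V_f)\to Y$.
The reductions of these maps glue to give $c$.

By construction, $c$ pulls the line bundle $\cI\cO_Y$ back to the relatively ample bundle $(I\cO_{Y^\flat})^\kappa$.
It therefore contracts no curve in the closed fiber.
Finally, a closed point of $Y_0$ is the reduction of an $\cO_C$-point of $Y$, and any such point lifts to $X_\infty$.
\end{proof}

\subsection{Lifting the Local Rings}

Fix a closed point $y^\flat\in Y^\flat$, with complete local ring $\Lambda^\flat$.
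Define
$$A=W[[z_0,\dots,z_d]],\qquad \varphi(z_i)=z_i^p,\qquad \Lambda=A/(w-p).$$
Then $(A,(w-p))$ is a prism as in (I1).
The ring $\Lambda$ is regular, $A/p=\Lambda^\flat$, and $\Lambda/J=\bar\Lambda$.
The map $R^\flat\to\Lambda^\flat$ induces $\rho:R\to\bar\Lambda$.
Let
$$\beta_1:\fS\to W(\bar\Lambda),\qquad \beta_2:A/J\to W(\bar\Lambda)$$
be the unique Frobenius-compatible lifts of the maps to $\bar\Lambda$.

\begin{claim}\label{Claim:Lift}
There is a local map $\theta:R\to\Lambda$ lifting $\rho$, and a trivialization of $(\theta^*\cP)(A)$, with two properties.
Its Frobenius matrix is $B^\flat$ modulo $p$.
Also $\beta_1$ and $\beta_2$ are maps to the same prism over $R$, and the resulting comparison of the two trivializations reduces to $1\in G(\bar\Lambda)$.
\end{claim}
\begin{proof}
View $(A/J,(p))$ as a prism over $R$ through $\rho$.
We first check that $\beta_1$ and $\beta_2$ induce the same map $k[[t]]\to W(\bar\Lambda)/p$.
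The kernel of $W(\bar\Lambda)/p\to\bar\Lambda$ has square zero, so any two lifts of an element of $\bar\Lambda$ have the same $p$-th power.
Thus the two maps agree on $p$-th powers.
By Claim \ref{Claim:Insep} we have $\rho(t_a)=y_a^p$, and each map sends $t_a$ to the $p$-th power of a lift of $y_a$.
So they agree on the $t_a$, and hence everywhere.

Consequently $\cP(\fS)$ and $\cP(A/J)$ are identified over $W(\bar\Lambda)$.
Choose the trivialization of $\cP(A/J)$ so that this identification reduces to $1$ in $G(\bar\Lambda)$.
Its matrix in $\bB(A/J)$ then has the same image in $\bB(\bar\Lambda)$ as $B^\flat\in\bB(A/p)$.
The two glue to a point of $\bB(A/pJ)$, which by smoothness lifts to a point of $\bB(A)$ over $u=w-p$.
By (I1) this is a deformation of $\cP_s$ over $\Lambda$.
By universality it is isomorphic to $\theta^*\cP$ for a unique $\theta$.

For $i\leq l$, apply (I1) and uniqueness to the regular ring $\Lambda/z_i$ and the prism $(A/z_i,(p))$.
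This gives $\theta\equiv\rho$ modulo $z_i$.
Moreover, our isomorphism with $\theta^*\cP$ is the tautological one over $A/z_i$.
For the difference is an automorphism $g\equiv1$ modulo the variables, and iterating $g=B\varphi(g)B^{-1}$ in $W[1/p][[z]]$ gives $g=1$.
As $J=\bigcap_{i\leq l}(z_i)$, the claim follows.
\end{proof}

Let $\Lambda_m=W[[z^{1/p^m}]]/(w-p)$, and let $\Lambda_\infty$ be the $p$-adic completion of their union.
Its tilt is the completed perfection of $\Lambda^\flat$.
By (b), the solution $x$ of $\cL(x)=B^\flat$ gives a section of $\theta^*X$ over $\Lambda_\infty[1/p]$.

\begin{claim}\label{Claim:f}
This section is defined over $\Lambda[1/p]$, and it extends to a morphism $f:\Spec\Lambda\to Y$.
\end{claim}
\begin{proof}
The section is defined over some $\Lambda_m[1/p]$ by \cite[5.4.53]{GR}.
As $\Lambda_m$ is a domain, its image is a connected component of $\theta^*X$.
We show that this component has degree one by looking over one local homomorphism $\Lambda\to\cO_C$.

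Take two extensions of this point to $\Lambda_\infty$, with tilts $\lambda_1,\lambda_2:\Lambda^\flat\to\cO_{C^\flat}$.
Then $\lambda_2(z_i)=\varepsilon^{b_i}\lambda_1(z_i)$, where $\varepsilon=(1,\zeta_p,\dots)$ and $b_i\in\Z_p$.
The corresponding maps $A\to\Ainf$ agree modulo
$$\mathfrak b=([\varepsilon^{1/p}]-1)\cdot\ker(\Ainf\to W(k_C)).$$
This ideal is $\varphi$-stable, and $\Ainf/\mathfrak b$ is an extension of $\Ainf/([\varepsilon^{1/p}]-1)$ by $W(k_C)$.
Both of these are $p$-complete and $p$-torsion free.
On both, the generator $([\varepsilon]-1)/([\varepsilon^{1/p}]-1)$ of the prism ideal acts as $p$.
So $\Ainf/\mathfrak b$ is a bounded prism.
It follows that the element $g$ comparing the two trivializations is $1$ modulo $\mathfrak b$.
Modulo $p$ this says
$$v(g-1)>\tfrac1{p-1}.$$

Put $x_j=\lambda_j(x)$.
The two values of our section differ by $\gamma=x_2^{-1}gx_1\in\Gamma$.
In the notation of Claim \ref{Claim:Insep},
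$$\gamma=\lambda_2(g_2)^{-1}\,\lambda_2(\tau)^{-1}\big[\lambda_2(g_1)^{-1}g\,\lambda_1(g_1)\big]\lambda_1(\tau)\,\lambda_1(g_2).$$
The bracket is congruent to $1$ to order greater than $1/(p-1)$, since $v(\varepsilon-1)=p/(p-1)$.
Conjugation by $\lambda_1(\tau)$ lowers the valuation of a root coordinate by at most $1/(p-1)$.
Also $\lambda_2(\tau)^{-1}\lambda_1(\tau)\equiv1$ and $\lambda_2(g_2)\equiv\lambda_1(g_2)$ modulo $\fm$.
Therefore $\gamma\equiv1$ modulo $\fm$, and so $\gamma=1$.

Finally, $I\Lambda^\flat$ is generated by a monomial $z^b$.
By Claim \ref{Claim:Ideal}, the ideal $\cI\Lambda$ has the same valuation as $z^{\kappa b}$ at every $\cO_C$-point.
As $\Lambda$ is normal, it follows that $\cI\Lambda=(z^{\kappa b})$ and that the section extends to $Y$.
\end{proof}

\subsection{Regular Model}

It remains to show that $f$ has degree one.
For a field $K$ with a real valuation, let $\gr K$ be its graded field of leading terms.
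The degree $[\gr K':\gr K]$ of an extension is the product of the ramification index and the residue degree.
For a perfectoid field, the map $\sharp$ identifies $\gr K^\flat$ with $\gr K$.
For a valuation $\xi$ on a function field we write $\gr\xi$ for the graded field.

Fix $i\leq l$, and let $\xi^\flat$ be the generic point of the component of $Y_0^\flat$ given by $z_i=0$.
We also regard it as a valuation.
Choose an embedding $\lambda:\Lambda\to\cO_C$ inducing the $z_i$-adic valuation.
Extend it to $\Lambda_\infty$, and let $\lambda^\flat$ be the tilt.
Extending $\lambda\theta$ to $R_\infty$ lifts $f(\lambda)$ to a point $\xi_\infty\in X_\infty(C)$.

\begin{claim}\label{Claim:Leading}
The tilt of $\xi_\infty$ has the same reduction in $Y_0^\flat(k_C)$ as $\lambda^\flat$, and the two give the same embedding $\gr\xi^\flat\to\gr C^\flat$.
\end{claim}
\begin{proof}
We have maps from $\fS$ and from $A$ to $\Ainf$.
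Their composites to $W(k_C)$ factor through $\beta_1$ and $\beta_2$.
By Claim \ref{Claim:Lift}, the two trivializations modulo $p$ therefore differ by some $g\in G(\cO_{C^\flat})$ with $g\equiv1$ modulo $\fm$.
The two values of $u$ both have the leading term of $p$.
So our two points of $\bY(\cO_{C^\flat})$ differ by an element of $G\times\Gm$ which is $1$ modulo $\fm$.
Such an element does not change the reduction.
It preserves each boundary divisor, so it also does not change the leading term of a local equation.
The reductions in $\Spec R^\flat$ agree because $\theta$ lifts $\rho$.
\end{proof}

Thus $f$ and $c$ agree on the perfection of each branch $z_i=0$, and hence on $\Spec\bar\Lambda^\perf$.
Let $y=c(y^\flat)$ and $O=\widehat\cO_{Y,y}$.
By Claim \ref{Claim:c} the fiber of $f$ over $y$ is a single point, so $\Lambda$ is finite over $O$.
By excellence $O$ is a normal domain of dimension $d+1$, so $O\to\Lambda$ is injective.
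In particular $\xi=c(\xi^\flat)$ is the generic point of a component of $Y_0$.

\begin{claim}\label{Claim:Degree}
We have $\gr\xi=\gr\xi^\flat$ inside $\gr C$.
Moreover $c$ is injective on the generic points of $Y_0^\flat$.
\end{claim}
\begin{proof}
Write $L=\gr\xi^\flat$.
Tilting the residue field of $\xi_\infty$ shows that $\gr\xi\subset L^\perf$.
The map $f$ shows that $\gr\xi$ lies in $\Frac(\Lambda^\flat/z_i)[z_i^{\pm1}]$.
This graded field has the same value group as $L$, and by excellence its residue field is separable over that of $L$.
Therefore $\gr\xi\subset L$.

Let $\sigma$, $\sigma_m$ and $\sigma^\flat$ be the valuations induced by $\xi_\infty$ on $\Frac R$, $\Frac R_m$ and $\Frac R^\flat$.
For large $m$ we claim that
\begin{equation}\label{Eq:Sandwich}
\gr\sigma\ \subset\ (\gr\sigma^\flat)^{1/p^m}\ \subset\ \gr\sigma_m.
\end{equation}
The first inclusion holds because $\gr\sigma\subset L\cap(\gr\sigma^\flat)^\perf$ and $L$ is finite over $\gr\sigma^\flat$.
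For the second, $\gr\sigma^\flat$ is generated by the residues of elements of $R^\flat$ together with the leading terms of finitely many other elements of $R^\flat$.
For large $m$ the $p^m$-th roots of all these have valuation less than $1$.
They then lift to elements of $R_m$ with the same leading terms, because $R_m/p=(R^\flat)^{1/p^m}/u$.

Let $\Gamma_\xi$ and $\Gamma_{\xi^\flat}$ be the stabilizers.
By equivariance $\Gamma_{\xi^\flat}\subset\Gamma_\xi$.
The valuations are discrete, so $|\Gamma_\xi|=[\gr\xi:\gr\sigma]$ and $|\Gamma_{\xi^\flat}|=[L:\gr\sigma^\flat]$.
Also $[L^{1/p}:L]=p^{d+1}$.
Using \eqref{Eq:Sandwich} we find
\begin{align*}
p^{m(d+1)}\,[L:\gr\xi]\,|\Gamma_\xi|&=[L^{1/p^m}:\gr\sigma]
=|\Gamma_{\xi^\flat}|\,[(\gr\sigma^\flat)^{1/p^m}:\gr\sigma]\\
&\leq|\Gamma_{\xi^\flat}|\,[\gr\sigma_m:\gr\sigma]\ \leq\ |\Gamma_\xi|\,p^{m(d+1)}.
\end{align*}
So equality holds throughout.
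This gives $L=\gr\xi$ and $\Gamma_{\xi^\flat}=\Gamma_\xi$, and shows that $\sigma_m$ is the only extension of $\sigma$.

Now suppose that a second generic point maps to $\xi$.
By the uniqueness of $\sigma_m$, it gives the same valuation on $R_\infty$, and hence the same $\sigma^\flat$.
It is then $\gamma\xi^\flat$ for some $\gamma\in\Gamma_\xi=\Gamma_{\xi^\flat}$, so it equals $\xi^\flat$.
\end{proof}

\begin{claim}\label{Claim:Main}
The scheme $\cY$ is regular and log smooth over $W$, and its reduced special fiber has normal crossings.
For every $s\in\cS(k)$, the map $c$ induces a $\Gamma$-equivariant isomorphism $Y_0^\flat\cong Y_0$.
\end{claim}
\begin{proof}
We compute the degree of $\Lambda$ over $O$ at the prime $\mathfrak p=O\cap z_0\Lambda$.
Any prime above $\mathfrak p$ has height one and contains $p$, so it is one of the $(z_i)$.
These lie on distinct components of $Y_0^\flat$.
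By Claim \ref{Claim:Degree}, only $(z_0)$ lies above $\mathfrak p$, and its ramification index is $1$.

The normalization of $O/\mathfrak p$ is $O'=\Frac(O/\mathfrak p)\cap(\Lambda/z_0)$.
Again by Claim \ref{Claim:Degree}, it contains the image of $\cO_{Y^\flat,y^\flat}$.
So it contains generators of the maximal ideal of $\Lambda/z_0$, and Nakayama's lemma gives $O'=\Lambda/z_0$.
The residue degree is therefore $1$.
Since $O$ is normal, we conclude that
$$O=\Lambda=W[[z_0,\dots,z_d]]/(w-p).$$
By Claim \ref{Claim:c} this accounts for every $k$-point of $\cY$, which proves the first assertion.

For the second, the map $c$ sends $\cO_{Y_0,y}$ into the intersection of the perfection of $\cO_{Y_0^\flat,y^\flat}$ with its completion $\bar\Lambda$.
By faithful flatness this intersection is $\cO_{Y_0^\flat,y^\flat}$.
So $c$ comes from a proper morphism $Y_0^\flat\to Y_0$.
This morphism is an isomorphism on complete local rings at closed points, and it is birational by Claim \ref{Claim:Degree}.
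Hence it is an isomorphism.
\end{proof}

\section{Semi-stable Models of Shimura Varieties}\label{Sec:Shimura}

We now apply Claim \ref{Claim:Main}, first to Shimura varieties of abelian type and then to the cusps of the Siegel variety.
We finish by explaining what the model records about a level structure.

\subsection{Abelian Type}\label{Sec:Abelian}

Take $\cS$ and $\cG$ as in part (1) of the Theorem, and let $G=\cG^{\mathrm{ad}}$.
The Shimura variety $X'$ of level $K(p)K^p$ is a torsor over $\cS[1/p]$ under a central quotient $\Gamma'$ of $\cG(\F_p)$.
Let $X$ be its pushout to $\Gamma$.

Imai, Kato and Youcis \cite{IKY} construct a display on the completion of $\cS$ whose \'etale realization is the $p$-power level tower.
They also show that its restriction to each complete local ring is Ito's universal deformation.
By Lemma \ref{Lemma:Normal}, then, $X$ is versal.
For $\cS=\mathcal A_{g,N}$ the same is true for every $p$.
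This follows from the Serre--Tate theorem and the classification of $p$-divisible groups by prismatic Dieudonn\'e crystals \cite[Theorem 4.74]{ALB}.

The map $X'\to X$ is a torsor over a union of components of $X$, under the kernel of $\Gamma'\to\Gamma$.
This kernel is a quotient of the group of $\F_p$-points of the center of $\cG$, so its order is prime to $p$.
By Abhyankar's lemma, the normalization $\cY'$ of $\cY$ in $X'$ is Kummer log \'etale over $\cY$.
It is therefore log smooth over $W$, and toroidal resolution proves part (1) of the Theorem.

\begin{remark}
Part (1), without the group action, also holds at any level $K_p$ with $K(p)\subset K_p\subset\cG(\Z_p)$ and $[K_p:K(p)]$ prime to $p$.
Indeed, Gabber's modification theorem \cite[VIII and X, Theorem 1.1]{IT} makes the quotient by such a group log smooth, after an equivariant projective modification of the special fiber.
This includes the analogues in every dimension of $X_0(p^2)$ and of the Cartan curves of \cite{EP}.
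\end{remark}

\subsection{Cusps of the Siegel Variety}

Let $\cS=\mathcal A_{g,N}$ and $X'=\mathcal A_{g,Np}$.
Let $\bar\cS$ be a smooth projective toroidal compactification of $\cS$ over $W$ \cite{FC}.
Extend $\cI$ to $\bar\cS$ by taking the schematic closure of its zero scheme.

\begin{claim}\label{Claim:Cusps}
The normalization in $X'$ of the blow-up of $\bar\cS$ along $\cI$ is log smooth over $W$, for the log structure given by the special fiber and the cusps.
\end{claim}
\begin{proof}
By \cite[III.7, IV.6]{FC}, the completion of $\bar\cS$ at a boundary point is a completion of a relative torus embedding $\Xi(\sigma)$.
Here $\Xi$ is a torsor under a split torus over an abelian scheme over some $\mathcal A_{g',N}$.
It parameterizes polarized $1$-motives with abelian part $A'$ and toric rank $a=g-g'$.
Away from the boundary, the universal polarized $p$-divisible group is that of the $1$-motive.
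By the Serre--Tate theorem for $1$-motives \cite{BM}, the construction of Section \ref{Sec:Abelian} applies to $\Xi$ as well.
We use the same $\kappa$ for $\cS$ and for the finitely many $\Xi$.

Over $\cO_C$, an isotropic lift of the top graded piece of the Tate module splits the weight filtration.
So the polarized $p$-divisible group of the $1$-motive is that of $A'\times E_0^a$, for a fixed ordinary elliptic curve $E_0/W$.
Let $\cI'$ be the integral closure of the pullback of $\cI$ along $A'\mapsto A'\times E_0^a$.
By the uniqueness in Claim \ref{Claim:Ideal}, the ideal $\cI$ is pulled back from $\cI'$, both on $\Xi$ and on the complement of the boundary in our completion.
The same then holds on the whole completion, because the boundary is a relative Cartier divisor over $\mathcal A_{g',N}$.

A level $p$ structure consists of a filtration of $\F_p^{2g}$, a level structure on the graded pieces, and a symplectic splitting of the weight filtration.
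A splitting is a choice of $p$-division points of the extension classes, together with symmetric $p$-th roots of the periods.
Splittings are thus parameterized by a finite cover $\Xi_1\to\Xi$, which is again a torsor under a split torus over a smooth $\mathcal A_{g',N}$-scheme.
The cover is equivariant for an isogeny of tori.
So the normalization of $\Xi(\sigma)$ in $\Xi_1$ is a relative torus embedding $\Xi_1(\sigma)$.

Let $\cY''$ be the normalization of the blow-up of $\cI'$ in the cover of graded level structures.
The model over $\Xi(\sigma)$ is then a disjoint union of copies of $\cY''\times_{\mathcal A_{g',N}}\Xi_1(\sigma)$.
Its open part over $\Xi$ is log smooth by Section \ref{Sec:Abelian}, and is smooth and surjective over $\cY''$.
Hence $\cY''$ is log smooth, and so is the whole product.
\end{proof}

Toroidal resolution now gives a regular log smooth scheme whose special fiber and cusps together have strict normal crossings.
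To obtain the form \eqref{Eq:w}, which does not mention the cusps, we choose the resolution more carefully.
The isogeny above is the $p$-th power map, so $\Xi_1(\sigma)$ is smooth over $\mathcal A_{g',N}$.
The cones of our model are therefore products of a cone of $\cY''$ and a regular cone on which $p$ has order zero.
We subdivide only the first factors, which are the faces spanned by the components of the special fiber.
The result is locally smooth over a good model of $\cY''[1/p]$, and this proves part (2).

Part (3) is the combinatorial semi-stable reduction theorem \cite[Chapter III]{KKMS}, which applies to any log smooth scheme of finite type over a discrete valuation ring \cite[\S1]{Sa}.

\subsection{Moduli-Theoretic Interpretation}

Claim \ref{Claim:Main} describes the special fiber purely in terms of $G$ and $\mu$.
If the display at $s\in\cS(k)$ has matrix $b\mu(-p)$, the reduced fiber of $\cY$ over $s$ is the reduced fiber of $\bY$ over $b\mu(0)$.
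A level structure on a lift of $s$ to $\cO_C$ is a solution $x$ of $\cL(x)=B$ over $C^\flat$.
Its specialization is the reduction of $(x,u)$ in $\bY$.

\begin{example}
Let $G=\mathrm{PGL}_2$ and $v(u)=1$, and write $x=g_1\,\mathrm{diag}(\tau,1)\,g_2$.
Let $\delta$ be the smaller of $v(\tau)$ and the valuation of the lower left entry of $\cL(g_2)$.
Comparing elementary divisors in $\cL(x)=B$ gives
$$(p+1)v(\tau)-2\delta=1,\qquad 0\leq\delta\leq v(\tau).$$
This is a segment.
The end $\delta=v(\tau)=1/(p-1)$ corresponds to the Igusa components.
At the other end, $\delta=0$, the bottom row of $g_2$ reduces into $\mathbb P^1\setminus\mathbb P^1(\F_p)$, which is the source of the Drinfeld components.

At a supersingular point $B=\left(\begin{smallmatrix}t&1\\u&0\end{smallmatrix}\right)$, and the first row of a solution in $\mathrm{GL}_2$ is a basis for the roots of $y=ty^p+u^py^{p^2}$.
We have $\delta=0$ exactly when all nonzero roots have the same valuation, that is, when $v(t)\geq p/(p+1)$.
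For $p=5$ this is the too-supersingular disk $v_5(j)\geq5/2$ of \cite{M}.
\end{example}

\begin{note}
We prove nothing about semi-stable reduction at level $\Gamma(p^m)$ for $m\geq2$, and there the Theorem as stated is false.
A proper log smooth model forces wild inertia to act trivially on $\ell$-adic cohomology \cite{N}.
But $X_0(125)$ is dominated by $X(25)$, and McMurdy observed that its stable model needs a ramification index divisible by $100$ \cite{M}.
\end{note}

\end{document}
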